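\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\oA}{\mathsf{A}}
\newcommand{\oS}{\mathsf{S}}
\newcommand{\ob}{\mathsf{b}}
\newcommand{\os}{\mathsf{s}}
\newcommand{\om}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\mathrm{Re\,}}
\newcommand{\im}{\mathrm{Im\,}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mez}{\frac{1}{2}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
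\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{The Sharp Regularity Condition for the $L^2$ Well Posedness of
Microlocally Symmetrizable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
G.~M\'etivier proved that a first order system with a Lipschitz microlocal
symmetrizer $S(t,x,\xi)$ is well posed in $L^2$ when its coefficients $A_j$
belong to $W^{2,\infty}$. We determine how much regularity is needed. Suppose
that the $A_j$ and $S$ are Lipschitz, that $\na_xA_j$ has modulus of continuity
$\omega$ in $x$ and that $\na_\xi S$ has modulus $\varpi$ in $\xi$, constant
moduli being allowed. All such systems are well posed in $L^2$ if and only if
$\omega(r)\int_r^1\varpi(\rho)\,d\rho/\rho$ is bounded. For Lipschitz
symmetrizers the threshold is therefore $\omega(r)=1/|\log r|$. Lipschitz
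coefficients are not enough, which answers a question of Colombini, Del Santo,
Fanelli and M\'etivier. For such coefficients we solve the Cauchy problem with a
loss of derivatives proportional to time, and we show that this loss occurs.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the Cauchy problem on $[0,T]\times\RR^d$ for an $N\times N$ system
\begin{equation}\label{eqt}
\left\{\begin{aligned}
&Lu:=\D_tu+\sum_{j=1}^dA_j(t,x)\D_{x_j}u+B(t,x)u=f,\\
&u_{|t=0}=u_0 .
\end{aligned}\right.
\end{equation}
It is called \emph{well posed in $L^2$} if all data $u_0\in L^2$ and
$f\in L^1([0,T];L^2)$ give rise to exactly one solution $u\in C^0([0,T];L^2)$, and
\begin{equation}\label{estim}
\|u(t)\|_{L^2}\le C\|u_0\|_{L^2}+C\int_0^t\|f(t')\|_{L^2}\,dt' .
\end{equation}
Friedrichs \cite{Fri} established this for hermitian $A_j\in W^{1,\infty}$ and
bounded $B$. For other systems, symmetry is replaced by the following notion,
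in which $A(t,x,\xi)=\sum\xi_jA_j(t,x)$.

\begin{defi}
A (microlocal) symmetrizer of $L$ is a hermitian matrix $S(t,x,\xi)$,
homogeneous of degree $0$ in $\xi\neq0$, such that $SA$ is hermitian and
$c\,\Id\le S\le C\,\Id$ for some $C\ge c>0$. It is called Lipschitz if it is
Lipschitz continuous on $[0,T]\times\RR^d\times S^{d-1}$.
\end{defi}

By a theorem of Ivrii and Petkov \cite{IP}, the estimate \eqref{estim} forces
the existence of a symmetrizer. The converse is false \cite{Str}. It remains
false for symmetrizers which are slightly less than Lipschitz in $x$
\cite{Met2} or in $t$ \cite{ColMet}. In the positive direction there are two
general results.

\begin{theo}[\cite{Met1}, \cite{Met2}]\label{old}
The problem \eqref{eqt} is well posed in $L^2$ in each of the following cases.

i) $A_j\in W^{1,\infty}$, and there is a symmetrizer which is $C^\infty$ in
$\xi\ne0$, all its $\xi$-derivatives being bounded and Lipschitz in $(t,x)$,
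uniformly for $|\xi|=1$.

ii) $A_j\in W^{2,\infty}$, and there is a Lipschitz symmetrizer.
\end{theo}

Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM} extended $i)$, with a
loss of derivatives, to log-Lipschitz dependence on $(t,x)$, keeping the
smoothness in $\xi$. Other sufficient conditions rest on the geometry of the
multiple characteristics \cite{MN,Nis}. In the introduction of \cite{CDFM} it
is left open whether the additional derivative of the coefficients in $ii)$ is
a matter of technique or a real necessity.

The purpose of this paper is to settle that question. Almost all of the
additional derivative can be removed, but not all of it. More generally, we find
the exact balance between the regularity of $A$ in $x$ and that of $S$ in $\xi$.

\bigbreak

By a \emph{modulus} we mean a nondecreasing function
$\omega:\,]0,\infty[\,\to\,]0,1]$ such that $\omega(r)/r$ is nonincreasing. Thus
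\begin{equation}\label{modulus}
\min(1,a)\,\omega(r)\le\omega(ar)\le\max(1,a)\,\omega(r),\qquad a,r>0 .
\end{equation}
We do not require $\omega(0+)=0$.

\begin{defi}
Given two moduli $\omega$ and $\varpi$, the system $L$ belongs to the class
$\cH(\omega,\varpi)$ if $A_j\in W^{1,\infty}([0,T]\times\RR^d)$,
$B\in L^\infty$, and $L$ has a Lipschitz symmetrizer $S$, with
\begin{align}
|\na_xA_j(t,x)-\na_xA_j(t,x')|&\le C\,\omega(|x-x'|),\label{hypA}\\
|\na_\xi S(t,x,\xi)-\na_\xi S(t,x,\xi')|&\le C\,\varpi(|\xi-\xi'|),
\qquad|\xi|,|\xi'|\ge1,\label{hypS}
\end{align}
for almost all pairs $(x,x')$, respectively $(\xi,\xi')$, uniformly in the
other variables.
\end{defi}

Condition \eqref{hypA} is empty when $\omega=1$, and so is \eqref{hypS} when
$\varpi=1$. A coefficient $A_0$ in front of $\D_t$, as in \cite{Met2}, is
removed on multiplying by $A_0^{-1}$, provided that it has the same regularity
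as the $A_j$. Introduce
\begin{equation}\label{defK}
K(r)=\omega(r)\int_r^1\varpi(\rho)\,\frac{d\rho}{\rho},\qquad0<r\le1 .
\end{equation}
Our first result contains both parts of Theorem~\ref{old}.

\begin{theo}\label{thsuff}
If $K$ is bounded, then the Cauchy problem \eqref{eqt} is well posed in $L^2$
for every $L\in\cH(\omega,\varpi)$.
\end{theo}

The second result is the exact converse.

\begin{theo}\label{thnec}
If $K$ is unbounded, there is a $2\times2$ system $L\in\cH(\omega,\varpi)$ on
$[0,1]\times\RR^2$, with real compactly supported $A_j$ and $B=0$, which has
the following properties.

i) The equation $Lu=0$ has smooth compactly supported solutions $u_\nu$ such
that $\|u_\nu(0)\|_{L^2}=1$ and $\|u_\nu(t)\|_{L^2}\to\infty$ for every
$t\in\,]0,1]$.

ii) For $f=0$ and some $u_0\in L^2$, the problem \eqref{eqt} has no solution in
$C^0([0,T];L^2)$, however small $T>0$ is.

If $\omega(0+)=\varpi(0+)=0$, the coefficients and the symmetrizer of this
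system are $C^1$ in all their variables.
\end{theo}

The two extreme cases deserve a separate statement.

\begin{cor}
i) All systems with a Lipschitz symmetrizer and Lipschitz coefficients
satisfying \eqref{hypA} are well posed in $L^2$ if and only if
$\omega(r)=O(1/|\log r|)$ as $r\to0$.

ii) All systems with Lipschitz coefficients and a Lipschitz symmetrizer
satisfying \eqref{hypS} are well posed in $L^2$ if and only if
$\int_0^1\varpi(\rho)\,d\rho/\rho<\infty$.
\end{cor}

In particular, in Theorem~\ref{old}~$ii)$ it suffices that the $A_j$ be
Lipschitz in $t$ and $C^{1,\alpha}$ in $x$ for some $\alpha>0$. This is the
regularity provided by $H^s$ solutions of quasilinear systems for $s>d/2+1$.
If $\omega(r)\approx|\log r|^{-\alpha}$ and $\varpi(r)\approx|\log r|^{-\beta}$
near $0$, with $\alpha,\beta\ge0$, then $K$ is bounded exactly when
$\alpha+\beta\ge1$ and $(\alpha,\beta)\neq(0,1)$. Hence even $C^1$ coefficients
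and a $C^1$ symmetrizer do not imply well posedness in $L^2$.

The third result describes what remains true when everything is merely
Lipschitz.

\begin{theo}\label{thloss}
i) Let $L\in\cH(1,1)$ with $B=0$. There is $\gamma>0$ such that, for
$0<s\le1$, $0<T_1\le T$ with $\gamma T_1<s$, $u_0\in H^s$ and
$f\in L^1([0,T_1];H^s)$, the problem \eqref{eqt} has a unique solution in
$C^0([0,T_1];H^{s-\gamma T_1})$. It satisfies
\begin{equation}\label{estloss}
\|u(t)\|_{H^{s-\gamma t}}\le C\|u_0\|_{H^s}
+C\int_0^t\|f(t')\|_{H^{s-\gamma t'}}\,dt' .
\end{equation}

ii) For $\omega=\varpi=1$, the example in Theorem~$\ref{thnec}$ can be chosen so
that, for some $\gamma_0>0$,
$\|u_\nu(t)\|_{L^2}/\|u_\nu(0)\|_{H^s}\to\infty$ whenever $0\le s<\gamma_0t$.
\end{theo}

\bigbreak

The positive results are proved in Section~\ref{secsuff}. At frequency $\lambda$
we localize in cubes of side $\lambda^{-1/2}$. This is the scale of the wave
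packets of \cite{Met2}, and of the partition of unity in H\"ormander's proof of
the sharp G{\aa}rding inequality \cite{Hor}. The Wick quantization used in
\cite{Met2} averages $S$ at this scale, whereas rough coefficients require an
energy which follows their finer oscillations. The new point is to replace $S$,
on each cube, by an approximate symmetrizer which is an \emph{affine function of
the coefficients} (Lemma~\ref{lemlin}). It is a finite sum of products of a
function of $(t,x)$ by a function of $\xi$, so it can be quantized without any
smoothing. All the errors are then bounded, except for scalar commutators
$[F(D),a]$ with $F$ and $a$ Lipschitz, whose norm is $O(1+K(\lambda^{-1/2}))$.

Frank \cite[Theorem 5]{Fra} recently showed, in answer to a question of Davies,
that such commutators are not controlled by the two Lipschitz constants. We need
a periodic version with the sharp rate (Lemma~\ref{lemriesz}), and we prove it
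in the appendix by means of Riesz products. Their use is modelled on the
treatment of Ornstein's non-inequalities by Kazaniecki and Wojciechowski
\cite{KW}.

A large commutator defeats one particular energy, but it does not by itself make
a solution grow. In Section~\ref{secex} we build a differential system whose
flow applies the multiplier $F(D)$, one frequency at a time, by resonant pulses
like the Rabi pulses of a two level atom. Alternating these pulses with shears
turns the commutator into an exponential amplification. The final example is
assembled from a sequence of time periodic blocks, in the tradition of
\cite{CDS,ColMet}.


\section{The boundedness of $K$ is sufficient for the $L^2$ well posedness}
\label{secsuff}

This section contains the proofs of Theorem~\ref{thsuff} and of
Theorem~\ref{thloss}~$i)$. We write $D=-i\D_x$, $L_1=L-B$ and
$\im X=(X-X^*)/2i$. The symbol $\|\cdot\|$ stands for the $L^2$ norm or for the
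operator norm on $L^2$. We fix $\vp\in C_0^\infty(\{|\xi|<2\})$ equal to $1$ for
$|\xi|\le1$. The parameter $\lambda\ge1$ is a frequency and
$$
\ell=\lambda^{-1/2}.
$$
Constants never depend on $\lambda$.

\subsection{Commutators with Lipschitz multipliers}

Let $F$ be a scalar function on $\RR^d$ such that, almost everywhere,
\begin{equation}\label{hypF}
|F|\le\lambda,\qquad|\na F|\le1,\qquad
|\na F(\xi)-\na F(\xi')|\le\varpi(|\xi-\xi'|/\lambda).
\end{equation}
For a scalar function $a\in W^{1,\infty}(\RR^d)$, put
$$
E(a)=[F(D),a]-\sum_j(D_ja)\,(\D_jF)(D).
$$

\begin{lem}\label{lemband}
If $a\in L^\infty$ has its spectrum in $\{|\xi|\le R\}$, then
$$
\|E(a)\|\le C\,\varpi(R/\lambda)\,R\,\|a\|_{L^\infty}.
$$
\end{lem}

\begin{proof}
Tile the frequency space by cubes $Q$ of side $R$ and write $u=\sum u_Q$
accordingly. The spectrum of $E(a)u_Q$ lies in the concentric cube $3Q$. Hence
$\|E(a)u\|^2\le3^d\sum\|E(a)u_Q\|^2$. Now $E(a)u_Q$ depends only on the
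restriction of $F$ to $3Q$, and it does not change when an affine function is
subtracted from $F$. We may therefore assume that
$|\na F|\le C\varpi(R/\lambda)$ and $|F|\le CR\varpi(R/\lambda)$ on $3Q$. Since
$\|\na a\|_{L^\infty}\le CR\|a\|_{L^\infty}$, each term of $E(a)u_Q$ has norm at
most $CR\varpi(R/\lambda)\|a\|_{L^\infty}\|u_Q\|$.
\end{proof}

\begin{prop}\label{propcomm}
Assume \eqref{hypF} and
\begin{equation}\label{hypa}
|a|\le\ell,\qquad|\na a|\le1,\qquad
|\na a(x)-\na a(x')|\le\omega(|x-x'|)+|x-x'|/\ell .
\end{equation}
Then $\|[F(D),a]\|\le C\,(1+K(\ell))$.
\end{prop}

\begin{proof}
Let $a_k=\vp(2^{-k}\ell D)a$ and define $n\ge0$ by $2^n\le1/\ell<2^{n+1}$. One
has $\|a-a_n\|_{L^\infty}\le C2^{-n}\ell\le C/\lambda$, so $[F(D),a-a_n]$ is
$O(1)$. As $\na a_n$ and $\na F$ are bounded, we are left with
$$
E(a_n)=E(a_0)+\sum_{k=1}^nE(a_k-a_{k-1}).
$$
By Lemma~\ref{lemband}, $E(a_0)=O(1)$. The function $a_k-a_{k-1}$ is the
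convolution of $a$ with a Schwartz kernel of width $2^{-k}\ell$, whose moments
vanish. Taylor's formula, \eqref{hypa} and \eqref{modulus} give
$$
\|a_k-a_{k-1}\|_{L^\infty}\le C\,2^{-k}\ell\,\big(\omega(\ell)+2^{-k}\big).
$$
Apply Lemma~\ref{lemband} with $R=2^{k+1}/\ell$, so that $R/\lambda=2^{k+1}\ell$:
$$
\sum_{k=1}^n\|E(a_k-a_{k-1})\|\le C+C\,\omega(\ell)\sum_{k=1}^n\varpi(2^{k+1}\ell).
$$
Finally $\varpi(2^{k+1}\ell)\le4\varpi(\rho)$ for $2^{k-1}\ell\le\rho\le2^k\ell$,
so the last sum is at most $C\int_\ell^1\varpi(\rho)\,d\rho/\rho$.
\end{proof}

\subsection{Linearization of the symmetrizer}

From now on $L\in\cH(\omega,\varpi)$, with no assumption on $K$. We write
$z=(t,x)$, and we extend $A$ and $S$ continuously to $\RR^{1+d}$ so that they
do not depend on $t$ for $t\le0$ and for $t\ge T$.

\begin{lem}\label{lemlin}
Let $Q\subset\RR^{1+d}$ be a cube of side $4\ell$ and center $\underline z$.
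There are real functions $g_k$ on $Q$, matrices $b_k(\xi)=\sum_j\xi_jb_{k,j}$
and hermitian matrices $\sigma_k(\xi)$, continuous for $\xi\ne0$, where $k$
takes at most $2dN^2$ values, such that on $Q$
\begin{gather}
A(z,\xi)=A(\underline z,\xi)+\sum_kg_k(z)\,b_k(\xi),\label{lin1}\\
g_k(\underline z)=0,\quad|g_k(z)-g_k(z')|\le2|z-z'|,\quad
|b_{k,j}|+|\sigma_k(\xi)|\le C,\label{lin2}\\
\big|\im\big(S(\underline z,\xi)b_k(\xi)+\sigma_k(\xi)A(\underline z,\xi)\big)\big|
\le C\ell|\xi| .\label{lin3}
\end{gather}
The constant $C$ depends only on $d$, $N$ and the Lipschitz constants of the
$A_j$ and of $S$ with respect to $z$.
\end{lem}

\begin{proof}
The matrices which are linear in $\xi$ form a real vector space of dimension
$2dN^2$. In this space consider the bounded set
$$
\Delta=\Big\{\frac{A(z,\cdot)-A(z',\cdot)}{|z-z'|}\ :\ z,z'\in Q,\ z\neq z'\Big\}.
$$
If $\Delta=\{0\}$ there is nothing to prove. Otherwise, as in Auerbach's lemma,
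choose in $\Delta$ a basis $(b_k)$ of its linear span whose volume is at least
half of the supremum over all such bases. By Cramer's rule, the coordinates of
every element of $\Delta$ in this basis lie in $[-2,2]$. Let $g_k(z)$ be the
coordinates of $A(z,\cdot)-A(\underline z,\cdot)$. If $b_k$ comes from the pair
$(z_k,z_k')$, set
$$
\sigma_k(\xi)=\frac{S(z_k,\xi)-S(z'_k,\xi)}{|z_k-z'_k|}.
$$
Then \eqref{lin1} and \eqref{lin2} hold. Moreover
$$
S(z_k,\xi)b_k(\xi)+\sigma_k(\xi)A(z'_k,\xi)
=\frac{(SA)(z_k,\xi)-(SA)(z'_k,\xi)}{|z_k-z'_k|}
$$
is hermitian. Replacing $S(z_k,\xi)$ by $S(\underline z,\xi)$ and $A(z'_k,\xi)$
by $A(\underline z,\xi)$ changes the left hand side by $O(\ell|\xi|)$, which
gives \eqref{lin3}.
\end{proof}

For $\nu\in\ZZ^{1+d}$ let $z_\nu=\ell\nu$. Choose real functions
$\chi\in C_0^\infty(]-1,1[^{1+d})$ and
$\tilde\chi\in C_0^\infty(]-2,2[^{1+d})$ such that
$\sum_\nu\chi(z-\nu)^2=1$ and $\tilde\chi=1$ on $[-1,1]^{1+d}$. Put
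$\chi_\nu(z)=\chi(z/\ell-\nu)$ and $\tilde\chi_\nu(z)=\tilde\chi(z/\ell-\nu)$.
Let $\psi\in C_0^\infty(\RR^d\setminus\{0\})$ be real and equal to $1$ for
$\mez\le|\xi|\le2$, and let $\Psi=\psi(D/\lambda)$.

Apply Lemma~\ref{lemlin} with $\underline z=z_\nu$, and define
$$
\oS_\nu=\Psi^2S(z_\nu,D),\quad\oA_\nu=A(z_\nu,D),\quad
\os_k=\Psi^2\sigma_k(D),\quad\ob_k=b_k(D),\quad h_k=\tilde\chi_\nu g_k .
$$
The last three objects depend on $\nu$ too. The $h_k$ are real, and on
$\RR^{1+d}$ they satisfy $|h_k|\le C\ell$ and $|\na_{t,x}h_k|\le C$. The local
symmetrizer and the local operator are
\begin{equation}\label{defSigma}
\Sigma_\nu(t)=\oS_\nu+\mez\sum_k(h_k\os_k+\os_kh_k),\qquad
P_\nu(t)=\oA_\nu+\sum_kh_k\ob_k .
\end{equation}
By \eqref{lin1}, the coefficients of $P_\nu$ and of $A(z,D)$ agree on the
support of $\chi_\nu$. The operator $\Sigma_\nu$ is self adjoint and
\begin{equation}\label{boundSigma}
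\|\oS_\nu\|\le C,\qquad\|\Sigma_\nu-\oS_\nu\|\le C\ell,\qquad\|\D_t\Sigma_\nu\|\le C .
\end{equation}

\begin{prop}\label{proplocal}
Uniformly in $\nu$ and $t$, for all $w\in H^1(\RR^d)$,
$$
\big|\im(\Sigma_\nu P_\nu w,w)\big|\le C\,(1+K(\ell))\,\|w\|^2 .
$$
\end{prop}

\begin{proof}
We compute modulo operators of norm $O(1)$. The differential operators $\oA_\nu$
and $\ob_{k'}$ commute with $h_k$ up to such errors. The terms of
$\Sigma_\nu P_\nu$ which are quadratic in the $h_k$ thus reduce to
$h_k\os_k\ob_{k'}h_{k'}$ and $\os_k\ob_{k'}h_kh_{k'}$. They are $O(1)$, because
$\|\os_k\ob_{k'}\|\le C\lambda$ and $\ell^2\lambda=1$. With
$X_k=\oS_\nu\ob_k+\os_k\oA_\nu$, there remains
\begin{align*}
\Sigma_\nu P_\nu&\equiv\oS_\nu\oA_\nu+\sum_k\oS_\nu\ob_kh_k
+\mez\sum_k\big(h_k\os_k\oA_\nu+\os_k\oA_\nu h_k\big)\\
&=\oS_\nu\oA_\nu+\mez\sum_k\big(h_kX_k+X_kh_k\big)+\mez\sum_k[\oS_\nu\ob_k,h_k].
\end{align*}
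The first term is self adjoint. By \eqref{lin3}, $\|\im X_k\|\le C\ell\lambda$,
so the imaginary part of the second term is $O(\ell^2\lambda)=O(1)$.

In the third term we sum over $k$ before estimating, since the $h_k$ are only
known to be Lipschitz. Introduce the matrices
$$
F_j(\xi)=\psi(\xi/\lambda)^2\xi_jS(z_\nu,\xi),\qquad
a_j=\sum_kh_kb_{k,j}=\tilde\chi_\nu\big(A_j-A_j(z_\nu)\big).
$$
The entry $(p,q)$ of $\sum_k[\oS_\nu\ob_k,h_k]$ is
$\sum_{j,r}[F_j^{pr}(D),a_j^{rq}]$. By \eqref{hypS}, \eqref{hypA} and
\eqref{modulus}, the functions $F_j^{pr}$ and $a_j^{rq}(t,\cdot)$ satisfy
\eqref{hypF} and \eqref{hypa} up to a fixed factor.
Proposition~\ref{propcomm} concludes the proof.
\end{proof}

\subsection{The estimate at a fixed frequency}

\begin{prop}\label{propdyad}
There are $\lambda_0\ge2$ and $C$ such that the following holds for
$\lambda\ge\lambda_0$, with $\Gamma=C(1+K(\lambda^{-1/2}))$. If
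$v\in W^{1,1}([0,T];L^2)$ has its spatial spectrum in
$\{\lambda/2\le|\xi|\le2\lambda\}$, then
\begin{equation}\label{estdyad}
\|v(t)\|\le Ce^{\Gamma t}\|v(0)\|+C\int_0^te^{\Gamma(t-t')}\|L_1v(t')\|\,dt' .
\end{equation}
\end{prop}

\begin{proof}
Let $w_\nu=\chi_\nu v$, so that $\sum\|w_\nu(t)\|^2=\|v(t)\|^2$, and define the
energy
$$
\cE(t)=\sum_\nu\big(\Sigma_\nu(t)w_\nu(t),w_\nu(t)\big).
$$

{\bf a)} Clearly $\cE\le C\|v\|^2$. Since $\Psi v=v$, one has
$\Psi w_\nu=w_\nu+[\Psi,\chi_\nu]v$. The inequality
$\sum_\nu|\chi_\nu(t,x)-\chi_\nu(t,y)|^2\le C\ell^{-2}|x-y|^2$, inserted in the
kernel of the commutator, gives by the inequalities of Minkowski and Young
$$
\Big(\sum_\nu\|[\Psi,\chi_\nu]v\|^2\Big)^{1/2}\le\frac{C}{\lambda\ell}\|v\|=C\ell\|v\| .
$$
As $(\oS_\nu w,w)\ge c\|\Psi w\|^2$, it follows from \eqref{boundSigma} that
$\cE\ge\frac c2\|v\|^2$ for large $\lambda$.

\medbreak
{\bf b)} Let $\Lambda_\nu=(\D_t\chi_\nu)\Id+\sum_j(\D_{x_j}\chi_\nu)A_j$. This
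matrix is $O(1/\ell)$ and vanishes outside the support of $\chi_\nu$. Moreover,
\begin{equation}\label{cancel}
\sum_\nu\chi_\nu\Lambda_\nu=0,\qquad
\D_tw_\nu=-iP_\nu w_\nu+\chi_\nu L_1v+\Lambda_\nu v .
\end{equation}
The function $\cE$ is absolutely continuous. Proposition~\ref{proplocal},
\eqref{boundSigma} and the bound $\sum\|\Lambda_\nu v\|^2\le C\ell^{-2}\|v\|^2$
yield
$$
\cE'\le C(1+K(\ell))\|v\|^2+C\|v\|\,\|L_1v\|+2|I|,\qquad
I=\sum_\nu(\oS_\nu w_\nu,\Lambda_\nu v).
$$

\medbreak
{\bf c)} It remains to show that $|I|\le C\|v\|^2$. Insert $\sum_\mu\chi_\mu^2=1$:
$$
I=\sum_{\mu,\nu}(\chi_\mu\oS_\nu w_\nu,\Lambda_\nu w_\mu).
$$
Only the pairs with $|\mu-\nu|_\infty\le1$ contribute. For them we use the
identity
$$
\chi_\mu\oS_\nu w_\nu-\chi_\nu\oS_\mu w_\mu
=[\chi_\mu,\oS_\nu]w_\nu+(\oS_\nu-\oS_\mu)\chi_\mu w_\nu+[\oS_\mu,\chi_\nu]w_\mu .
$$
Here $\|\oS_\nu-\oS_\mu\|\le C\ell$. The symbol of $\oS_\nu$ has Lipschitz
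constant $O(1/\lambda)$, so that
$$
\|[\chi_\mu,\oS_\nu]\|\le\frac C\lambda\int|\eta|\,|\hat\chi_\mu(t,\eta)|\,d\eta
\le\frac C{\lambda\ell}=C\ell .
$$
The right hand side of the identity is therefore
$O(\ell(\|w_\mu\|+\|w_\nu\|))$ in $L^2$. Hence
$$
I=\sum_\mu\Big(\oS_\mu w_\mu,\sum_\nu\chi_\nu\Lambda_\nu w_\mu\Big)+O(\|v\|^2),
$$
and the sum vanishes by \eqref{cancel}. Gronwall's lemma now gives
\eqref{estdyad}.
\end{proof}

\subsection{Proof of Theorem~\ref{thsuff} and of Theorem~\ref{thloss} i)}

Let $\Theta_0=\vp(D)$ and $\Theta_n=\vp(2^{-n}D)-\vp(2^{1-n}D)$ for $n\ge1$. For
$|s|\le1$ we use on $H^s$ the norm $\|u\|_s^2=\sum4^{ns}\|\Theta_nu\|^2$. The
following standard lemma is proved at the end of the section.

\begin{lem}\label{lemCM}
If $\|a\|_{W^{1,\infty}(\RR^d)}\le1$ and $0\le s\le1$, then
$$
\sum_n4^{ns}\|[a,\Theta_n]\D_{x_j}u\|^2\le C\|u\|_s^2,\qquad
\sum_n4^{-ns}\|[a,\Theta_n\D_{x_j}]u\|^2\le C\|u\|_{-s}^2 .
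$$
\end{lem}

We treat the two theorems together, with $s(t)=s-\gamma t$. For
Theorem~\ref{thsuff} we take $s=\gamma=0$. For Theorem~\ref{thloss} we replace
$T$ by $T_1$. In that case $K(2^{-n/2})=\frac n2\log2$, and we choose $\gamma$
so that $\Gamma\le C+\gamma n\log2$ when $\lambda=2^n$. In both cases
\eqref{estdyad} gives
\begin{equation}\label{estn}
2^{ns(t)}\|\Theta_nu(t)\|\le C2^{ns}\|\Theta_nu(0)\|
+C\int_0^t2^{ns(t')}\|L_1\Theta_nu(t')\|\,dt' .
\end{equation}
When $2^n<\lambda_0$ this follows instead from
$\|A(z,D)\Theta_nu\|\le C\|\Theta_nu\|$.

\medbreak
{\bf a)} \emph{Estimates and uniqueness.} Suppose that $\|u(t)\|_{s(t)}$ and
$\|Lu(t)\|_{s(t)}$ are integrable on $[0,T]$. Then
$u\in W^{1,1}([0,T];H^{-1})$ and \eqref{estn} applies, with
$$
L_1\Theta_nu=\Theta_n(Lu-Bu)+\sum_j[A_j,\Theta_n]\D_{x_j}u .
$$
Recall that $B=0$ unless $s(t)\equiv0$. Minkowski's inequality and
Lemma~\ref{lemCM} give
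$$
\Big(\sum_n\sup_{t'\le t}4^{ns(t')}\|\Theta_nu(t')\|^2\Big)^{1/2}
\le C\|u(0)\|_s+C\int_0^t\big(\|Lu\|_{s(t')}+\|u\|_{s(t')}\big)dt' .
$$
If $u(0)\in H^s$, the right hand side is finite. Thus $\sum\Theta_nu$ converges
in $C^0([0,T];H^{s(T)})$, and Gronwall's lemma yields \eqref{estim} or
\eqref{estloss}. Uniqueness in Theorem~\ref{thsuff} follows. For uniqueness in
Theorem~\ref{thloss}, apply the estimate with $s(T)>0$ in place of $s$, on
successive intervals of length less than $s(T)/\gamma$.

\medbreak
{\bf b)} \emph{Existence.} The matrix $S^{-1}$ symmetrizes $A^*$ and has the
same regularity as $S$. Hence Proposition~\ref{propdyad} applies, backward in
time, to $L_1'=\D_t+\sum A_j^*\D_{x_j}$. In the case of Theorem~\ref{thloss} we
take $\gamma$ large enough for this operator too. For
$\phi\in C_0^\infty([0,T[\times\RR^d)$,
$$
L'_1\Theta_n\phi=\Theta_n(B^*\phi-L^*\phi)+\sum_j[A_j^*,\Theta_n\D_{x_j}]\phi .
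$$
Arguing as in a), with the second inequality of Lemma~\ref{lemCM}, we get
$$
\|\phi(t)\|_{-s(t)}\le C\int_t^T\|L^*\phi(t')\|_{-s(t')}\,dt' .
$$
The map $L^*\phi\mapsto(u_0,\phi(0))+\int_0^T(f,\phi)\,dt$ is therefore well
defined, and continuous for the Hilbert norm
$(\int_0^T\|\cdot\|^2_{-s(t)}dt)^{1/2}$. It is represented by a function $u$
with $\int_0^T\|u\|_{s(t)}^2dt<\infty$. This function solves \eqref{eqt}, and
step a) applies to it. \qed

\begin{proof}[Proof of Lemma~$\ref{lemCM}$]
We use the theorem of Coifman and Meyer \cite{CoMe}: if
$|\D^\alpha p(\xi)|\le C_\alpha(1+|\xi|)^{1-|\alpha|}$ for all $\alpha$, then
$\|[a,p(D)]\|\le C\|a\|_{W^{1,\infty}}$, where $C$ depends only on $d$ and the
$C_\alpha$. If $q$ is a symbol of order $0$, the identity
$[a,q(D)]\D_{x_j}=[a,q(D)\D_{x_j}]+q(D)(\D_{x_j}a)$ then shows that $[a,q(D)]$
maps $H^{-1}$ to $L^2$. Uniformly in the signs, the finite sums
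$\sum\pm\Theta_n$ and $\sum\pm2^{-n}\Theta_n\D_{x_j}$ are of order $0$, while
$\sum\pm2^n\Theta_n$ and $\sum\pm\Theta_n\D_{x_j}$ are of order $1$. Averaging
the squared norms over the signs gives both inequalities for $s=0$ and $s=1$.
The other values follow by interpolation.
\end{proof}


\section{Counterexamples}\label{secex}

We now prove Theorem~\ref{thnec} and Theorem~\ref{thloss}~$ii)$. The space
variables are $(x,y)\in\RR^2$, with dual variables $(\xi,\eta)$. The circle
$\TT=\RR/2\pi\ZZ$ carries its normalized measure, and there $D=-i\,d/d\theta$.
The construction starts from the next lemma, whose proof is deferred to the
appendix.

\begin{lem}\label{lemriesz}
There are an integer $M\ge8$ and constants $c,C>0$ with the following property.
For every modulus $\varpi$, $\delta>0$ and $n\ge1$, there are a real function
$F\in C_0^\infty(]0,M^n[)$, a real trigonometric polynomial $G$ of degree at
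most $M^n$ and a unit vector $\mathbf e\in L^2(\TT)$ such that
\begin{gather}
|F|\le M^n/4,\qquad|F'|+|F''|+|F'''|\le C,\qquad|G|\le\pi,\qquad|G'|\le1,\label{FG1}\\
|F'(s)-F'(s')|\le C\varpi(\delta|s-s'|),\label{FG2}\\
\big(i[G,F(D)]\mathbf e,\mathbf e\big)\ge c\,W,\qquad
W:=\sum_{j=0}^{n-1}\varpi(\delta M^j).\label{FG3}
\end{gather}
\end{lem}

From it we obtain smooth systems which are bounded in $\cH(\omega,\varpi)$ and
whose solutions grow at the rate allowed by Proposition~\ref{propdyad}.

\begin{prop}\label{propblock}
Fix $\omega$ and $\varpi$. There are $c,C>0$, and for each $\rho\in\,]0,1]$ a
number $K_0(\rho)$, such that the following holds. Let $\delta^{-1}$ be a
positive integer, let $\lambda=\delta^{-20}$, and assume that
$K(1/\lambda)\ge K_0(\rho)$. Then there is a real $2\times2$ system
$\D_t+A_1(t,x)\D_x+A_2(t,x)\D_y$ on $[0,1]\times\RR^2$, with smooth coefficients
and a smooth symmetrizer $S(t,\xi,\eta)$, such that:

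i) $|A_j|\le C\delta^6$, \ $|\na_{t,x}A_j|\le C\omega(1/\lambda)$ \ and \
$|\na^2_{t,x}A_j|\le C\lambda\,\omega(1/\lambda)$;

ii) $S\ge\mez\Id$ and $|S-\Id|+|\D_tS|\le C\rho$. For $|(\xi,\eta)|\ge1$, one
has $|\na_{\xi,\eta}S|\le C\varpi(\rho)$, and \eqref{hypS} holds with the
constant $C$;

iii) for every disc $\cD$ of radius at least $\rho$, the homogeneous system has
a smooth solution $u$, supported in $[0,1]\times\cD$, with
\begin{equation}\label{growth}
\|u(0)\|_{L^2}=1,\qquad\|u(0)\|_{H^1}\le C\lambda^2,\qquad
\|u(t)\|_{L^2}\ge c\,e^{c\,tK(1/\lambda)}.
\end{equation}
\end{prop}

The proof occupies the next three subsections. We write
$\omega_*=\omega(1/\lambda)$ and $K_*=K(1/\lambda)$, and all constants are
independent of $\rho$ and $\delta$. Since $K_*\le\omega_*\log\lambda$, a large
$K_0(\rho)$ makes $\delta/\rho$ as small as we wish, and it ensures that
\begin{equation}\label{deltaomega}
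\delta\le\omega_* .
\end{equation}

\subsection{Pulses and shears}

Let $n$ be the largest integer such that $\delta M^n\le\rho$, and take $F$, $G$
and $\mathbf e$ from Lemma~\ref{lemriesz}. By monotonicity and \eqref{modulus},
$$
\frac1{20}\int_{1/\lambda}^1\varpi(r)\frac{dr}r\le\int_\delta^1\varpi(r)\frac{dr}r
\le(M\log M)\,W+\log(M/\rho).
$$
So, if $K_0(\rho)$ is large enough,
\begin{equation}\label{WK}
\omega_*W\ge cK_* .
\end{equation}
Define
$$
m(\zeta)=1+\delta F(\zeta/\delta),\qquad m_k=m(\delta k)\quad(k\in\ZZ).
$$
The function $m-1$ is supported in $]0,\rho[$ and $|m-1|\le\rho/4$. Its
derivative has modulus $C\varpi$, and so $|m'|\le C\varpi(\rho)$. Moreover
$|m''|\le C\delta^{-1}$ and $|m'''|\le C\delta^{-2}$. The remaining parameters
are
\begin{gather*}
\mu=\delta\lambda,\qquad\tau=\delta^2,\qquad p=\delta^{-3},\qquad q=\delta^{-6},
\qquad\tau'=\frac\tau{2p+1},\\
\vartheta_k=\frac\pi2\min\big\{1,(2-2|k|/p)_+\big\},\qquad
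\eps_k=\frac{\delta\vartheta_k}{2\pi q}=O(\delta^7).
\end{gather*}
For $|k|\le p$, consider the symbol
\begin{equation}\label{defAk}
\cA_k(\xi,\eta)=\begin{pmatrix}\xi-\delta k\eta&\eps_km_k\,\eta\\
\eps_km_k^{-1}\eta&-(\xi-\delta k\eta)\end{pmatrix}.
\end{equation}
Fix $\beta\in C_0^\infty(]0,1[)$ with $\beta\ge0$ and $\int\beta=1$. We use two
kinds of elementary systems. The \emph{pulse} of index $k$ acts on an interval
$[t_0,t_0+\tau']$:
\begin{equation}\label{pulse}
\D_t\pm\frac{2\pi q}{\mu\tau'}\,\beta\Big(\frac{t-t_0}{\tau'}\Big)\cA_k(\D_x,\D_y).
\end{equation}
The \emph{shear} is scalar and acts on an interval $[t_0,t_0+\tau]$:
\begin{equation}\label{shear}
\D_t\pm\frac{\omega_*}{\mu}\,\beta\Big(\frac{t-t_0}{\tau}\Big)G(\mu x)\,\D_y .
\end{equation}
A \emph{cycle} is made of four consecutive stages of length $\tau$:
\begin{enumerate}
\item the pulses $k=-p,\dots,p$ with the sign $+$;
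\item the shear with the sign $+$;
\item the pulses $k=p,\dots,-p$ with the sign $-$;
\item the shear with the sign $-$.
\end{enumerate}
Our system is obtained by repeating this cycle periodically from $t=0$.

One has $q/(\mu\tau')\le C\delta^8$ and $\tau'\ge\delta^5/3$, and the
coefficients of $\cA_k$ are $O(\delta^{-2})$. The coefficients of a pulse and
their first two derivatives are thus $O(\delta^6)$, $O(\delta)$ and
$O(\delta^{-4})$. For a shear they are $O(\delta^{19})$, $O(\omega_*)$ and
$O(\lambda\omega_*)$, since $|G''|\le M^n\le1/\delta$ by Bernstein's inequality.
With \eqref{deltaomega}, this proves $i)$.

\subsection{The symmetrizer}

Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\zeta=\xi/\eta$. For real $s$, the product
$\big(\diag(1,m(\zeta)^2)+sJ\big)\cA_k(\zeta,1)$ is symmetric if and only if
$$
\eps_km_k-s(\zeta-\delta k)=s(\zeta-\delta k)+\eps_km(\zeta)^2/m_k .
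$$
This equation is solved by
$$
s_k(\zeta)=\frac{\eps_k}{2m_k}\,\frac{m_k^2-m(\zeta)^2}{\zeta-\delta k}
=-\frac{\eps_k}{2m_k}\int_0^1(m^2)'\big(\delta k+r(\zeta-\delta k)\big)\,dr .
$$
The integral shows that $s_k$, $s_k'$ and $s_k''$ are $O(\delta^7)$,
$O(\delta^6)$ and $O(\delta^5)$. In the region $|\zeta|\ge2$ one has $m=1$.
There, either $s_k=0$, or $0<\delta k<1$ and $s_k$ is $\eta/(\xi-\delta k\eta)$
times a constant of size $O(\delta^7)$. Hence $m(\xi/\eta)$ and $s_k(\xi/\eta)$
extend smoothly to $(\xi,\eta)\neq0$, and the norm of $s_k$ in $C^2(S^1)$ is
$O(\delta^5)$.

Take a real $\tilde\beta\in C_0^\infty(]0,1[)$ equal to $1$ on the support of
$\beta$. During a pulse of index $k$ put
$$
S=\diag\big(1,m(\xi/\eta)^2\big)
+\tilde\beta\Big(\frac{t-t_0}{\tau'}\Big)s_k(\xi/\eta)\,J ,
$$
and during the shears keep only the first term. This defines a smooth
symmetrizer, with $|\D_tS|\le C\delta^7/\tau'\le C\delta^2$. The other
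assertions in $ii)$ follow from the bounds on $m$ and $s_k$, and from
\eqref{modulus}.

\subsection{Amplification of the solutions}

We first consider solutions $e^{i\lambda y}U(t,\mu x)$ with
$U(t,\cdot)\in L^2(\TT;\CC^2)$. On this space define
$$
\om=1+\delta F(D),\qquad\cM=\diag(\om,\om^{-1}),\qquad
Z=e^{-i\kappa G},\quad\kappa=\delta\omega_*,
$$
and let $\cR$ be the unitary operator which acts on the mode $e^{il\theta}$ by
the matrix $e^{-i\vartheta_lJ}$. The shears with signs $+$ and $-$ multiply $U$
by $Z$ and $Z^*$. If $\Pi$ is the propagator of the first stage, that of the
third is $\Pi^{-1}$. The propagator of a cycle is therefore
$$
\cT=Z^*\,\Pi^{-1}Z\,\Pi .
$$

\begin{lem}\label{lemcycle}
In operator norm,
$$
\cM^{-1/2}\cT\cM^{1/2}=H+O(\delta^3),\qquad H:=\cM^{-1/2}Z^*\cM Z\cM^{-1/2}.
$$
The propagators between two times of the same cycle are uniformly bounded, in
both directions of time.
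\end{lem}

\begin{proof}
The pulse of index $k$ and sign $+$ acts on the mode $e^{il\theta}$ by
$e^{-iX}$, where
$$
X=\frac{2\pi q}\mu\cA_k(\mu l,\lambda)=
\begin{pmatrix}2\pi q(l-k)&\vartheta_km_k\\
\vartheta_km_k^{-1}&-2\pi q(l-k)\end{pmatrix}.
$$
One has $X^2=\Omega^2\Id$ with $\Omega=(4\pi^2q^2(l-k)^2+\vartheta_k^2)^{1/2}$.
If $l\neq k$, then $|X|\le C\Omega$ and $\Omega\in2\pi\ZZ+O(1/q)$, because $q$ is
an integer. In this case
$$
e^{-iX}=\cos\Omega\ \Id-i\,\Omega^{-1}\sin\Omega\ X=\Id+O(1/q).
$$
If $l=k$, then $X=\vartheta_lJ\,\diag(m_l^{-1},m_l)$. For each $l$, either
$m_l=1$, or $0<l<1/\delta$ and $\vartheta_l=\pi/2$. In both cases
$$
e^{-iX}=e^{-i\vartheta_lJ}\diag(m_l^{-1},m_l).
$$
The last matrix is the identity when $|l|>p$. Multiplying the $2p+1$ pulses, we
obtain, uniformly on all the modes,
$$
\Pi=\cR\cM^{-1}+O(p/q)=\cR\cM^{-1}+O(\delta^3).
$$
Next, $|\vartheta_l-\vartheta_{l'}|\le\pi|l-l'|/p$, and $|k\hat G(k)|\le1$. Hence
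$$
\|[\cR,Z]\|\le\kappa\|[\cR,G]\|\le\frac{\pi\kappa}p\sum_{|k|\le1/\delta}|k\hat G(k)|
\le C\delta^3 .
$$
Thus $\cT=Z^*\cM Z\cM^{-1}+O(\delta^3)$, which is the first assertion.

Conjugation by $\diag(1,m_k)$ makes $\cA_k$ symmetric, so any part of a pulse
has a bounded propagator. Products of complete pulses within a stage are bounded
by the computation above, and the shears are unitary. The same holds for the
inverses.
\end{proof}

The operator $H$ is self adjoint and positive, and $H-\Id$ has finite rank.
Since $\kappa\delta=\tau\omega_*$ and $\kappa^2\le\tau$, Taylor's formula gives
$$
Z^*\om Z=\om+\tau\omega_*\,i[G,F(D)]+O(\tau).
$$
Test $H$ on the vector $\cM^{1/2}(\mathbf e,0)$, and use \eqref{FG3} and
\eqref{WK}. For large $K_*$ we find
\begin{equation}\label{topeig}
\varrho:=\|H\|\ge\frac{(Z^*\om Z\mathbf e,\mathbf e)}{(\om\mathbf e,\mathbf e)}
\ge1+c\,\tau K_*\ge1+\tau .
\end{equation}
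So $\varrho$ is an eigenvalue of $H$. Let $\Phi$ be a unit eigenvector, and take
$U(0)=\cM^{1/2}\Phi$. For integers $0\le j\le1/\tau$, Lemma~\ref{lemcycle} gives
$$
\|\cM^{-1/2}\cT^j\cM^{1/2}-H^j\|\le(\varrho+C\delta^3)^j-\varrho^j
\le\varrho^j(e^{C\delta}-1)\le\mez\varrho^j .
$$
Therefore $\|U(4j\tau)\|\ge c\varrho^j$. As $\tau K_*\le1$, the second part of
the lemma and \eqref{topeig} imply that
\begin{equation}\label{growthU}
\|U(t)\|\ge c\,e^{c\,tK_*}\|U(0)\|,\qquad0\le t\le1 .
\end{equation}
Furthermore, the eigenvalue equation reads
$$
(\varrho-1)U(0)=\big(Z^*(\cM-\Id)Z-(\cM-\Id)\big)\cM^{-1/2}\Phi ,
$$
and the range of $\cM-\Id$ consists of trigonometric polynomials of degree at
most $1/\delta$. Thus $U(0)$ is smooth and $\|DU(0)\|\le C\delta^{-3}$.

It remains to localize. Each pulse is conjugate to a symmetric system by a
constant matrix, and each shear is a transport equation. The system therefore
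preserves smoothness and propagates supports at a speed $O(\delta^6)$, which is
less than $\rho/4$. Let $r\ge\rho$ be the radius of $\cD$, and let $a\cD$ denote
the concentric disc of radius $ar$. Multiply $e^{i\lambda y}U(0,\mu x)$ by a
cut-off function which is supported in $\frac34\cD$, equals $1$ on $\mez\cD$ and
has gradient $O(1/r)$. The solution $u$ with these data is supported in $\cD$
for $0\le t\le1$, and it coincides with $e^{i\lambda y}U(t,\mu x)$ on
$\frac14\cD$. Since the period $2\pi/\mu$ is much smaller than $r$,
$$
\|u(t)\|_{L^2}\ge cr\|U(t)\|,\qquad\|u(0)\|_{L^2}\le Cr,\qquad
\|u(0)\|_{H^1}\le Cr\mu\delta^{-3}\le Cr\lambda^2 .
$$
After normalization, \eqref{growthU} gives \eqref{growth}.
Proposition~\ref{propblock} is proved. \qed

\subsection{Proof of Theorem~\ref{thnec} and of Theorem~\ref{thloss} ii)}

Suppose that $K$ is unbounded. By \eqref{modulus},
$K(r)\le2^{20}K((j+1)^{-20})$ for $(j+1)^{-20}\le r\le j^{-20}$. Hence $K$ is
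unbounded along the sequence $j^{-20}$.

Choose discs $\cD_\nu$, $\nu\ge1$, of radii $r_\nu\le1$, such that the $3\cD_\nu$
are pairwise disjoint and shrink to the origin. Put $\rho_\nu=r_\nu^2$, and
choose $\lambda_\nu=\delta_\nu^{-20}$, with $\delta_\nu^{-1}$ an integer, such
that
$$
K(1/\lambda_\nu)\ge\max\{K_0(\rho_\nu),\nu^2\}.
$$
Let $A_j^\nu$, $S^\nu$ and $u_\nu$ be given by Proposition~\ref{propblock}, with
$u_\nu$ supported in $[0,1]\times\cD_\nu$. By translating and rescaling two fixed
functions with values in $[0,1]$, construct $\chi_\nu\in C_0^\infty(2\cD_\nu)$
equal to $1$ on $\cD_\nu$, and $\tilde\chi_\nu\in C_0^\infty(3\cD_\nu)$ equal to
$1$ on $2\cD_\nu$. Define $L=\D_t+A_1\D_x+A_2\D_y$ and $S$ by
$$
A_j=\sum_\nu\chi_\nu A_j^\nu,\qquad S=\Id+\sum_\nu\tilde\chi_\nu(S^\nu-\Id).
$$
Then $S$ is a symmetrizer of $L$, and $Lu_\nu=0$.

Because $\delta_\nu\le\min\{r_\nu,\omega(1/\lambda_\nu)\}$, the products
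$\chi_\nu A_j^\nu$ still obey the bounds $i)$ of Proposition~\ref{propblock}, now
for the derivatives in $(t,x,y)$. Between two points at distance $h$, their
gradients thus vary by at most
$$
C\omega(1/\lambda_\nu)\min(1,\lambda_\nu h)\le C\omega(h).
$$
The terms $\tilde\chi_\nu(S^\nu-\Id)$ satisfy \eqref{hypS} uniformly. Their
$C^1$ norms on $[0,1]\times\RR^2\times S^1$ are $O(r_\nu+\varpi(\rho_\nu))$. In
both series the terms have disjoint supports, and therefore
$L\in\cH(\omega,\varpi)$. If $\omega(0+)=\varpi(0+)=0$, the $C^1$ norms of the
terms tend to $0$, and both series converge in $C^1$.

Assertion $i)$ of Theorem~\ref{thnec} follows from \eqref{growth}. For $ii)$,
let $u_0=\sum2^{-\nu}u_\nu(0)$, and suppose that $u\in C^0([0,T];L^2)$ is a
solution. Then $\tilde\chi_\nu u$ and $2^{-\nu}u_\nu$ solve the same Cauchy
problem for $\D_t+\chi_\nu(A_1^\nu\D_x+A_2^\nu\D_y)$. This system and its
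symmetrizer $S^\nu$ are smooth, so the two solutions coincide by
Theorem~\ref{thsuff}. Hence $\|u(t)\|_{L^2}\ge c\,2^{-\nu}e^{ct\nu^2}$ for all
$\nu$, which is impossible for $t>0$.

Finally, when $\omega=\varpi=1$, one has $K(1/\lambda)=\log\lambda$. Then
\eqref{growth} and interpolation give
$$
\|u_\nu(t)\|_{L^2}\ge c\lambda_\nu^{ct},\qquad
\|u_\nu(0)\|_{H^s}\le C\lambda_\nu^{2s}\quad(0\le s\le1).
$$
This is Theorem~\ref{thloss}~$ii)$, with $\gamma_0=\min(c/2,1)$. \qed


\section{Appendix : Riesz products and commutators}

We prove Lemma~\ref{lemriesz}. The integer $M\ge8$ is fixed at the very end, and
until then the constants do not depend on it. Indices run from $0$ to $n-1$, and
integrals are taken over $\TT$. Put
$$
w_j=\varpi(\delta M^j),\qquad c_j(\theta)=\cos(M^j\theta),\qquad
R_j=\prod_{l<j}(1+c_l),\qquad d_j=R_jc_j .
$$
If the $p_l$ are trigonometric polynomials of degree at most $2$, then
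\begin{equation}\label{means}
\int\prod_lp_l(M^l\theta)=\prod_l\int p_l ,
\end{equation}
because a relation $\sum k_lM^l=0$ with $|k_l|\le2$ forces all the $k_l$ to
vanish.

\subsection{A lower bound in $L^1$}

Much more general inequalities of the following type are due to Lata{\l}a
\cite{Lat} and to Bonami, Lata{\l}a, Nayar and Tkocz \cite{BLNT}. The case we
need has a short proof.

\begin{lem}\label{lemL1}
There are numbers $b_j=\pm w_j$ such that $Y=\sum b_jd_j$ satisfies
$\|Y\|_{L^1}\ge W/188$.
\end{lem}

\begin{proof}
By \eqref{means}, $\int|d_j|\ge\int R_jc_j^2=\mez$. On $[-1,1]$ one has
$\sqrt{1+s}\le1+s/2-s^2/12$. So, for $j\le k$,
$$
\int|d_jd_k|^{1/2}\le\int R_j\prod_{j\le l<k}(1+c_l)^{1/2}
\le\Big(\frac{23}{24}\Big)^{k-j}.
$$
Let $f_j=(w_j|d_j|)^{1/2}$. Then
$\|\sum f_j\|^2_{L^2}\le\sum_{j,k}\sqrt{w_jw_k}\,(23/24)^{|j-k|}\le47W$, and
$$
\frac W2\le\int\sum_jf_j^2\le\big\|\max_jf_j\big\|_{L^2}\sqrt{47W}.
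$$
Therefore $\int\max_jw_j|d_j|\ge W/188$. At each point, the average of
$|\sum\pm w_jd_j|$ over all the signs is at least $\max_jw_j|d_j|$. Hence one
choice of signs has the required property.
\end{proof}

\subsection{The multiplier}

Fix $\phi\in C_0^\infty(]-\mez,\mez[)$, with values in $[0,1]$ and equal to $1$
on $[-\frac14,\frac14]$. Let $I_j$ be the set of the integers
$M^j+\sum_{l>j}\epsilon_lM^l$ with $\epsilon_l\in\{0,1\}$, and define
$$
F=\sum_jF_j,\qquad F_j(s)=b_jM^j\sum_{k\in I_j}\phi\Big(\frac{s-k}{M^j}\Big).
$$
Then $F$ is supported in $]0,M^n[$ and $|F|\le\sum M^j\le M^n/4$. Since
$\sum_{l<j}M^l\le M^j/7$, one has
\begin{equation}\label{digits}
F\Big(\sum_j\epsilon_jM^j\Big)=\sum_j\epsilon_jb_jM^j,\qquad\epsilon_j\in\{0,1\}.
\end{equation}
On the support of $F'_j$ the distance to $M^j\ZZ$ is at least $M^j/4$. On the
support of $F_l$, for $l<j$, it is at most $M^j/7+M^j/16<M^j/4$. The $F_j'$
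therefore have pairwise disjoint supports, which gives the bounds on $F'$, $F''$
and $F'''$. It also gives \eqref{FG2}, because by \eqref{modulus}
$$
|F_j'(s)-F'_j(s')|\le Cw_j\min(1,M^{-j}|s-s'|)\le C\varpi(\delta|s-s'|).
$$

\subsection{End of the proof of Lemma~\ref{lemriesz}}

Take $\mathbf e(\theta)=2^{-n/2}\prod_j(1+e^{iM^j\theta})$, which has norm $1$.
By \eqref{digits},
$$
|e^{itF(D)}\mathbf e|^2=\prod_j\big(1+\cos(M^j(\theta+b_jt))\big).
$$
Integrate against a real trigonometric polynomial $G$ and differentiate at $t=0$:
\begin{equation}\label{current}
\big(i[G,F(D)]\mathbf e,\mathbf e\big)=\sum_jb_j\int G\,h_j,\qquad
h_j=R_j\,c_j'\prod_{l>j}(1+c_l).
\end{equation}
We compare $h_j$ with $d_j'$. Expanding the last product, we get
$$
h_j-d_j'=\sum_{l\ge j}p_{j,l}\,c_l,\qquad p_{j,j}=-R_j',\qquad
p_{j,l}=R_jc_j'\prod_{j<k<l}(1+c_k)\quad(l>j).
$$
By \eqref{means}, $\|p_{j,j}\|_{L^1}\le\sum_{k<j}M^k\le2M^{j-1}$, and
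$\|p_{j,l}\|_{L^1}\le M^j$ for $l>j$. The degree of $p_{j,l}$ is at most $M^l/2$,
so the spectrum of $p_{j,l}c_l$ lies in $\{|k|\ge M^l/2\}$. In the integral
$\int Gp_{j,l}c_l$ we may thus replace $G$ by $G-\vp(4M^{-l}D)G$, with $\vp$ as
in Section~\ref{secsuff}. This function is bounded by $CM^{-l}\|G'\|_{L^\infty}$.
Hence, if $|G'|\le1$,
$$
\Big|\int G\,(h_j-d_j')\Big|\le\frac CM+C\sum_{l>j}M^{j-l}\le\frac{C'}M ,
$$
and \eqref{current} gives
\begin{equation}\label{final}
\big(i[G,F(D)]\mathbf e,\mathbf e\big)\ge-\int G'\,Y-\frac{C'}MW .
\end{equation}
The polynomial $Y$ has mean zero and degree at most $2M^{n-1}$. Let $V$ be a de
la Vall\'ee Poussin kernel of degree at most $4M^{n-1}$, with $\hat V(k)=1$ for
$|k|\le2M^{n-1}$. It is real and even, and $\|V\|_{L^1}\le3$. Define $G$ as the
primitive with mean zero of
$$
G'=-\frac14\Big(V*\mathrm{sign}\,Y-\int\mathrm{sign}\,Y\Big).
$$
Then $G$ has degree at most $M^n$, $|G'|\le1$, $|G|\le\pi$ and
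$-\int G'Y=\frac14\|Y\|_{L^1}$. By Lemma~\ref{lemL1}, the right hand side of
\eqref{final} is at least $(1/752-C'/M)W$. Choosing $M$ large yields
\eqref{FG3}. \qed


\end{document}
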